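\documentclass[a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{TheoremA}{Theorem}
\renewcommand{\theTheoremA}{\Alph{TheoremA}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\GL}{GL}
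\DeclareMathOperator{\Aut}{Aut}

\title{Subvarieties of Shimura varieties with basic reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how large a family of abelian varieties in characteristic zero can be if all of its members have supersingular reduction at a given place. In the moduli space of $g$-dimensional principally polarized abelian varieties the maximal dimension is $\lfloor g/2\rfloor$, and Hodge generic families attain it.

For a Shimura variety of Hodge type, we bound the dimension of a subvariety with basic reduction by the $\Q_p$-rank of the adjoint group of self-quasi-isogenies. The bound is sharp if the Shimura variety is projective and its adjoint group is $\Q_p$-simple.
\end{abstract}

\tableofcontents

\addsec{Introduction}

The reduction modulo $p$ of a Shimura variety contains many subvarieties with no evident counterpart in characteristic zero. Oort \cite{Oo04} organized them by means of two foliations of each Newton stratum. Along a \emph{central leaf} the $p$-divisible group is constant, and along an \emph{isogeny leaf} the abelian variety is constant up to isogeny. Central leaves are quasi-affine and isogeny leaves are complete. The corresponding foliations for Shimura varieties of Hodge type with parahoric level are studied in \cite{Kim,HK,Hes}. In particular, Hesse \cite{Hes} shows that the groups of self-quasi-isogenies and the Igusa varieties do not depend on the parahoric level.

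This article asks how much of the isogeny direction comes from characteristic zero. Keel and Sadun \cite{KS} proved Oort's conjecture that for $g\ge3$ the moduli space $\cA_g$ has no complete subvariety of codimension $g$ in characteristic zero, so that the locus of $p$-rank zero does not lift. On the other hand, the Shimura varieties uniformized by Drinfeld's upper half space \cite{Dr} reduce entirely into the basic locus. Kottwitz \cite[\S6]{Kot} showed that essentially no other \emph{Shimura variety} does so. We consider arbitrary subvarieties.

\begin{TheoremA}[Corollaries \ref{cor:siegel-bound} and \ref{cor:siegel}]
Let $p$ be any prime and let $g\ge2$.
\begin{enumerate}[(1)]
\item Let $X$ be a closed subvariety of $\cA_g$ over $\mathbb C_p$. If all points of $X$ have good reduction with the same Newton polygon, then $\dim X\le\lfloor g/2\rfloor$.
\item There are complete subvarieties of dimension $\lfloor g/2\rfloor$ all of whose points have supersingular reduction and whose monodromy has finite index in $\mathrm{Sp}_{2g}(\Z)$. Their union is Zariski dense in $\cA_g$.
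\end{enumerate}
\end{TheoremA}

For comparison, the supersingular locus has dimension $\lfloor g^2/4\rfloor$ \cite{LO}. The best earlier bound in (1) known to us is the one for all complete subvarieties, due to Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST}. It is $\max(g-1,\lfloor\lfloor g/2\rfloor^2/4\rfloor)$ in general, and $g-1$ through a very general point.

The number $\lfloor g/2\rfloor$ has a group-theoretic meaning. Let $S$ be a Shimura variety of Hodge type with group $G$. Let $J$ be the group of self-quasi-isogenies of a basic point, and let $r$ be the $\Q_p$-rank of $J^\ad$.

\begin{TheoremA}[Theorem \ref{thm:bound}]
A closed subvariety of $S$ with basic reduction has dimension at most $r$.
\end{TheoremA}

We prove that the preimage of such a subvariety in the Rapoport--Zink space is finite over an affine space. Its coherent cohomology is then the cohomology of a group which acts freely on a building of dimension $r$. This occupies Sections \ref{sec:estimate}--\ref{sec:bound}.

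In the opposite direction, the dimensions of the central leaves tell us which Newton strata a subvariety can be made to avoid.

\begin{TheoremA}[Theorem \ref{thm:construction}]
Let $0\le d\le\dim S$. Suppose that $S$ is projective, or that $S$ is a Siegel variety and $d<g$. Then $S$ has a projective subvariety of dimension $d$ whose reduction meets only central leaves of dimension at most $d$.
\end{TheoremA}

If $G^\ad$ is $\Q_p$-simple, every non-basic central leaf has dimension greater than $r$. The two results therefore meet.

\begin{TheoremA}[Corollary \ref{cor:equality}]
Suppose that $S$ is projective and $G^\ad$ is $\Q_p$-simple. Then the maximal dimension of a closed subvariety of $S$ with basic reduction is exactly $r$.
\end{TheoremA}

Drinfeld's case is the one where $r=\dim S$. We do not prove sharpness when $G^\ad$ has several $\Q_p$-simple factors, or for non-projective $S$ other than Siegel varieties.

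\subsection*{Acknowledgements}

Several ideas are borrowed. The interpretation of weak admissibility by geometric invariant theory is due to Rapoport and Zink \cite{RZ} and Totaro \cite{To}. Computing the cohomology of a quotient from a Stein covering follows the treatment of Drinfeld's space by Schneider and Stuhler \cite{SS}. Proposition \ref{prop:finite} is suggested by Hansen's conjecture that local Shimura varieties are Stein, which we do not use. The construction rests on Scholze's integral models \cite{Sch} and on the Newton stratification of the flag variety of Caraiani and Scholze \cite{CS}.

\section{Background}

Throughout, $C=\mathbb C_p$, with residue field $k$. Analytic spaces are Berkovich spaces unless we say otherwise. To speak of monodromy we fix an isomorphism $C\cong\mathbb C$.

\subsection{Reduction types}

Fix a Shimura datum of Hodge type with group $G$, cocharacter $\mu$ and embedding $G\hookrightarrow\mathrm{GSp}_{2g}$. Fix an embedding of the reflex field in $C$. Let $\cA$ be the moduli scheme over $\cO_C$ of principally polarized abelian schemes of dimension $g$ with full level $N$, where $N\ge3$ is prime to $p$.

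Let $S$ be the Shimura variety over $C$ of level $K=K_pK^p$. It has dimension $n=\langle2\rho,\mu\rangle$, where $2\rho$ is the sum of the positive roots. Transition maps between levels are finite and surjective, so we may shrink $K$ freely. We assume that $K_p$ lies in a parahoric subgroup and that the Hodge embedding gives a finite morphism $S\to\cA_C$.

Let $\cH$ be the first de Rham cohomology of the abelian scheme over $S$, and let $\cF\subset\cH$ be its Hodge filtration. The line bundle $\omega=\bigwedge^g\cF$ is ample.

A point $x\in S(C)$ with good reduction has a Newton class $b(x)$ in Kottwitz's set $B(G,\mu)$. For $b\in B(G,\mu)$, let $\nu_b$ be its dominant Newton point and $D_b$ the associated isocrystal over $\breve\Q_p$. This isocrystal has dimension $2g$, and its slopes lie in $[0,1]$ and add up to $g$. Let $J_b$ be the $\Q_p$-group of its tensor-preserving automorphisms. For the basic class, $J=J_b$ is an inner form of $G_{\Q_p}$. We put
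\[
r=\operatorname{rank}_{\Q_p}J^\ad .
\]

\begin{Example}\label{ex:rank}
In the Siegel case, $J$ is the group of similitudes of a hermitian form of rank $g$ over the quaternion division algebra over $\Q_p$. Hence $r=\lfloor g/2\rfloor$. If $G^\ad_{\Q_p}=\mathrm{PGL}_{a+c}$ and $\mu$ has signature $(a,c)$, then $r=\gcd(a,c)-1$.
\end{Example}

\begin{Definition}
A \emph{family} is a connected reduced $C$-scheme $X$ with a finite morphism $X\to S$. It has \emph{reduction type $b$} if every $x\in X(C)$ has good reduction and $b(x)=b$. If $b$ is basic, we say that $X$ has \emph{basic reduction}.
\end{Definition}

\begin{Lemma}\label{lem:proper}
A family of reduction type $b$ is projective, and its reduction is a complete subvariety of the Newton stratum of $b$.
\end{Lemma}

\begin{proof}
Let $Y$ be the closure of the image of $X$ in the minimal compactification of $\cA$. Every closed point of $Y_k$ is the specialization of a non-empty open subset of $Y_C^\an$, hence of a point coming from $X(C)$. So $Y$ does not meet the boundary, and $X$ is finite over the projective scheme $Y_C$.

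Now take the closure of the image of $X$ in an integral model of $S$ finite over $\cA$. It is proper, and every closed point of its special fibre again comes from $X(C)$.
\end{proof}

\subsection{Central leaves and isogeny leaves}

We write
\[
d(b)=\langle2\rho,\nu_b\rangle .
\]
This is the dimension of the central leaves in the Newton stratum of $b$ \cite[Cor.~5.3.1]{Kim}. It is an increasing function of $b$.

\begin{Lemma}\label{lem:leaf}
A complete irreducible subvariety of $\cA_k$ with constant Newton polygon lies in an isogeny leaf.
\end{Lemma}

\begin{proof}
This is a well-known consequence of Oort's almost product structure \cite[Thm.~5.3]{Oo04}. Each irreducible component of a Newton stratum is the image of a finite morphism from a product $T\times I$. Here $T$ is finite over a central leaf, and each $\{t\}\times I$ maps into an isogeny leaf. A central leaf is locally closed in an Ekedahl--Oort stratum, and these strata are quasi-affine \cite{Oo01}. So a complete irreducible subvariety of $T\times I$ projects to a point of $T$.
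\end{proof}

\subsection{Rapoport--Zink uniformization}

For an isocrystal $D'$, let $t_N(D')$ be the sum of its slopes. Let $D$ be an isocrystal with $t_N(D)=g$, and let $E$ be a field extension of $\breve\Q_p$. A $g$-dimensional subspace $F\subset D_E$ is \emph{weakly admissible} if
\begin{equation}\label{eq:wa}
\dim(F\cap D'_E)\le t_N(D')\qquad\text{for all sub-isocrystals }D'\subset D .
\end{equation}

\begin{Fact}\label{fact:unif}
Let $U\subset S^\an$ be one of the following:
\begin{enumerate}[(a)]
\item the tube of the basic locus, with $b$ the basic class;
\item for $S=\cA_C$, the tube of a finite union of isogeny leaves of type $b$.
\end{enumerate}
Then each connected component of $U$ is an open subspace of a quotient $\Gamma\backslash M$, with the following properties.
\begin{enumerate}[(1)]
\item $M$ is a connected component of the generic fibre of the Rapoport--Zink space of $b$, at level $K_p$.
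\item $\Gamma$ is a discrete torsion-free subgroup of $J_b(\Q_p)$ which stabilizes $M$, and $M\to\Gamma\backslash M$ is a topological covering with group $\Gamma$.
\item There is a $\Gamma$-equivariant isomorphism $\cH|_M\cong D_b\otimes\cO_M$. Under it, $\cF$ is weakly admissible at every point of $M$.
\end{enumerate}
\end{Fact}

For Siegel and PEL data, see \cite[Thms.~6.23, 6.30, 6.36]{RZ}, and \cite[Ch.~5]{RZ} for (3). For Hodge type, the uniformization is given by \cite{PR,GLX}; see also \cite{DHKZ}. Property (3) is inherited from the Siegel case. The absence of torsion comes from $N\ge3$.

\begin{Lemma}\label{lem:cd}
The cohomological dimension of $\Gamma$ is at most $r$ in case (a), and at most $\lfloor g/2\rfloor$ in case (b). In both cases $|\det(\gamma\mid D_b)|=1$ for $\gamma\in\Gamma$.
\end{Lemma}

\begin{proof}
The Kottwitz invariant of the universal quasi-isogeny is constant on $M$. Hence $\Gamma$ has unit similitude factors, which gives the last assertion.

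In case (a), the same constancy shows that all $\Q_p$-rational characters of $J$ have absolute value one on $\Gamma$. So $\Gamma$ acts properly on the building of $J^\ad$. The action is free because $\Gamma$ has no torsion. The building is contractible of dimension $r$.

In case (b), the lattice in the slope zero part of $D_b$ defined by the \'etale part of the $p$-divisible group is also constant on $M$. So $\Gamma$ stabilizes it. The action on slopes $>1/2$ is determined by duality and the similitude factor. Thus $\Gamma$ embeds discretely in
\[
\prod_{0<\lambda<1/2}\GL_{m_\lambda}(B_\lambda)\ \times\ H .
\]
Here $m_\lambda$ is the multiplicity of the simple isocrystal of slope $\lambda$ and $B_\lambda$ is its endomorphism algebra. The slope $1/2$ part has dimension $2s$, and $H$ is the group of similitudes with unit multiplier of a quaternionic hermitian form of rank $s$.

The product acts properly on a Euclidean building of dimension $\sum m_\lambda+\lfloor s/2\rfloor$; we use the extended buildings of the general linear factors. A simple isocrystal of slope in $(0,1/2)$ has dimension at least $3$. Hence $3\sum m_\lambda+s\le g$, and the building has dimension at most $\lfloor g/2\rfloor$.
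\end{proof}

\subsection{The Hodge--Tate period map}

Let $S_\infty$ be the Shimura variety at infinite level at $p$, and let $\pi\colon S_\infty\to\Fl$ be its Hodge--Tate period map. Here $\Fl$ is the $n$-dimensional flag variety of $(G,\mu)$, viewed as an \emph{adic} space. It lies in the Lagrangian Grassmannian of $C^{2g}$, hence in a projective space $\mathbb P$ by the Pl\"ucker embedding. The map $\pi$ is compatible with the Hodge embedding \cite[\S2]{CS}. We denote specialization maps by $\spe$.

\begin{Fact}\label{fact:strata}
There is a decomposition $\Fl=\bigsqcup_{b\in B(G,\mu)}\Fl^b$ with the following properties.
\begin{enumerate}[(1)]
\item A point lies in the same stratum as its rank one generization.
\item For each $b$, the union $\bigcup_{b'\ge b}\Fl^{b'}$ is closed.
\item $\Fl^b$ has Krull dimension $n-d(b)$.
\item If $x\in S_\infty(C)$ has good reduction, then $\pi(x)\in\Fl^{b(x)}$.
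\end{enumerate}
\end{Fact}

See \cite[\S3, Prop.~4.2.23, \S4.3]{CS}. Beyond the PEL case, see \cite[\S5]{CFS} for (3) and \cite{PR,DHKZ} for (4).

\begin{Remark}\label{rem:bad}
If $x\in S_\infty(C)$ has bad reduction, the Lagrangian $\pi(x)\subset C^{2g}$ contains a non-zero vector of $\Q_p^{2g}$. Indeed it contains the Tate module of the torus in the Raynaud extension; see \cite[\S III.3]{Sch}.
\end{Remark}

\begin{Fact}[Scholze]\label{fact:model}
Let $\cA_m^*$ be the minimal compactification over $C$ of the Siegel variety of level $Np^m$. For large $m$ it has a flat projective model $\mathfrak A$ over $\cO_C$, together with a finite morphism $\bar\pi\colon\mathfrak A_k\to\mathbb P_k$, such that
\[
\bar\pi(\spe x)=\spe\pi(x_\infty)
\]
whenever a point $x_\infty$ of infinite level lies over $x\in\cA_m^*(C)$.
\end{Fact}

This model is constructed in the proof of \cite[Thm.~IV.3.1]{Sch}, by applying \cite[Lem.~II.1.1]{Sch} to finite level approximations of the Pl\"ucker coordinates of $\pi$. Their reductions generate an ample line bundle on $\mathfrak A_k$ and define $\bar\pi$.

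\section{Families with basic reduction}

The classical example of a complete family in the basic locus is Moret-Bailly's pencil of supersingular abelian surfaces. It does not lift to characteristic zero, since its base is $\mathbb P^1$. Suitable \emph{unions} of such lines do lift: by \v Cerednik and Drinfeld they occur as reductions of Shimura curves. So the deformation theory of a single isogeny leaf cannot answer our question. We use instead the group $\Gamma$, which records how the leaves are glued together.

\subsection{A uniform semistability estimate}\label{sec:estimate}

Let $D$ be an isocrystal with $t_N(D)=g$ and slope decomposition $D=\bigoplus D_\lambda$. Choose an integer $e>0$ such that $e\lambda\in\Z$ for all slopes $\lambda$. Define
\[
\chi\colon\Aut(D)\to\Q_p^\times,\qquad \chi(\gamma)=\prod_\lambda\det(\gamma\mid D_\lambda)^{e\lambda}.
\]
Write $D=D_1\oplus\dots\oplus D_s$ with the $D_i$ simple, and choose a basis adapted to this decomposition. We use the resulting supremum norms on all tensor constructions, over any complete extension of $C$.

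\begin{Lemma}\label{lem:estimate}
Let $W$ be a compact set of weakly admissible points in the analytic Grassmannian of $g$-planes in $D_C$. There is a constant $c>0$ such that
\[
\|\gamma v\|^e\ \ge\ c\,|\chi(\gamma)|\,\|v\|^e
\]
for all $\gamma\in\Aut(D)$, all $F\in W$ and all $v\in\bigwedge^gF$.
\end{Lemma}

\begin{proof}
Let $A$ be the group of automorphisms $(p^{a_1},\dots,p^{a_s})$ of $\bigoplus D_i$, with $a_i\in\Z$. The group $\Aut(D)$ is a product of general linear groups over division algebras. The Cartan decomposition gives a compact subset $\Omega$ with $\Aut(D)=\Omega A\Omega$.

Elements of $\Omega$ change norms and $|\chi|$ by bounded factors. The set $\Omega W$ is again compact and consists of weakly admissible points. So it suffices to treat $\gamma\in A$. There are finitely many orderings of the $a_i$, so we may assume $a_1\ge\dots\ge a_s$.

Put $t_i=t_N(D_i)$. For $\kappa=(\kappa_i)$ with $\sum\kappa_i=g$, let $v_\kappa$ be the component of $v$ in $\bigotimes_i\bigwedge^{\kappa_i}D_i$. Call $\kappa$ \emph{small} if
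\[
\kappa_1+\dots+\kappa_j\le t_1+\dots+t_j\qquad\text{for all }j .
\]
Since $\sum t_i=g$, summation by parts gives $\sum a_i\kappa_i\le\sum a_it_i$ for small $\kappa$. Hence for such $\kappa$
\begin{equation}\label{eq:small}
\|\gamma v\|\ \ge\ |p|^{\sum a_i\kappa_i}\|v_\kappa\|\ \ge\ |p|^{\sum a_it_i}\|v_\kappa\|\ =\ |\chi(\gamma)|^{1/e}\|v_\kappa\| .
\end{equation}

Given $F\in W$, define $\kappa$ by
\[
\kappa_1+\dots+\kappa_j=\dim\bigl(F\cap(D_1\oplus\dots\oplus D_j)\bigr).
\]
It is small by \eqref{eq:wa}. A basis of $F$ adapted to these intersections shows that $v_\kappa\ne0$ when $v\ne0$. So
\[
F\longmapsto\max_{\kappa\text{ small}}\|v_\kappa\|/\|v\|
\]
is a positive continuous function on $W$. It has a positive minimum, and \eqref{eq:small} finishes the proof.
\end{proof}

\subsection{Functions on the covering}

Let $X$ be a family of reduction type $b$. Assume that $b$ is basic or that $S=\cA_C$. By Lemmas \ref{lem:proper} and \ref{lem:leaf}, $X$ is projective and $X^\an$ maps into one of the quotients $\Gamma\backslash M$ of Fact \ref{fact:unif}. Put
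\[
\widetilde X=X^\an\times_{\Gamma\backslash M}M .
\]
This is a topological covering of $X^\an$ with group $\Gamma$. It need not be connected.

\begin{Proposition}\label{prop:finite}
There is a finite morphism from $\widetilde X$ to an analytic affine space.
\end{Proposition}

\begin{proof}
Put $D=D_b$ and take $e,\chi$ as in Section \ref{sec:estimate}. Choose a compact subset $\Delta\subset\widetilde X$ with $\Gamma\Delta=\widetilde X$.

\emph{Step 1: a line bundle.} On $\widetilde X$, the bundle $\omega^e$ is a subbundle of the constant bundle with fibre $(\bigwedge^gD)^{\otimes e}$. Multiply the action of $\Gamma$ on both bundles by $\chi^{-1}$. The subbundle descends to a line bundle $L$ on $X^\an$, which is algebraic by GAGA.

The bundle $L\otimes\omega^{-e}$ has locally constant transition functions. It therefore has a connection, and hence degree zero, on every smooth projective curve mapping to $X$. So $L$ is ample.

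By construction there is a $\Gamma$-equivariant embedding as a subbundle
\[
L|_{\widetilde X}\hookrightarrow V\otimes\cO_{\widetilde X},\qquad V=\bigl(\textstyle\bigwedge^gD\bigr)^{\otimes e}\otimes\chi^{-1}.
\]
Its coordinates $P_l$ are sections of $L^{-1}$ on $\widetilde X$ with no common zero. Fix a continuous metric on $L$ over $X^\an$. Put
\[
\alpha(x)=\max_l|P_l(x)|=\|u\|_V/|u|\qquad(0\ne u\in L(x)).
\]
Apply Lemma \ref{lem:estimate} to the image of $\Delta$ in the Grassmannian. It gives $\alpha(\gamma x)\ge c\,\alpha(x)$ for $x\in\Delta$ and $\gamma\in\Gamma$. Hence there is a constant $c_1$ with
\begin{equation}\label{eq:alpha}
\alpha\ge c_1>0\quad\text{on all of }\widetilde X .
\end{equation}

\emph{Step 2: the functions.} Choose $j>0$ such that $\cH^\vee\otimes L^j$ is generated on $X$ by finitely many sections $\sigma_i$. Then $\|h\|_x=\max_i|\sigma_i(h)|$ is a continuous metric on $\cH$ over $X^\an$.

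Let $(h_a)$ be our basis of $D$, viewed as sections of $\cH$ on $\widetilde X$. The products
\[
f_{l,i,a}=P_l^{\,j}\,\sigma_i(h_a)
\]
are analytic \emph{functions} on $\widetilde X$. They define a morphism $f$ to an affine space, and
\[
\max_{l,i,a}|f_{l,i,a}(x)|=\alpha(x)^j\beta(x),\qquad\text{where }\beta(x)=\max_a\|h_a\|_x .
\]

\emph{Step 3: properness.} Over $\Delta$, the metric $\|\cdot\|_x$ is uniformly equivalent to the constant norm on $D$. So there is $c_2>0$ such that for $x\in\Delta$ and $\gamma\in\Gamma$
\begin{equation}\label{eq:beta}
\beta(\gamma x)=\max_a\|\gamma^{-1}h_a\|_x\ \ge\ c_2\|\gamma^{-1}\| ,
\end{equation}
where $\|\gamma^{-1}\|$ is the operator norm on $D$.

Automorphisms of $D$ of bounded norm and unit determinant form a compact set. Since $\Gamma$ is discrete, Lemma \ref{lem:cd} shows that only finitely many $\gamma$ have $\|\gamma^{-1}\|$ below a given bound. By \eqref{eq:alpha} and \eqref{eq:beta}, the preimage of a closed polydisc under $f$ lies in finitely many translates of $\Delta$. It is therefore compact. The space $\widetilde X$ is separated, and it has no boundary because it is locally isomorphic to $X^\an$. Thus $f$ is proper.

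\emph{Step 4: the fibres.} Let $Y$ be a fibre of $f$, over a point with completed residue field $E$. It is proper over $E$. The map $Y\to X_E^\an$ is proper and locally an immersion, hence finite. So $Y$ is projective and $L$ is ample on it. But the $P_l$ generate $L^{-1}$, so $Y$ contains no curve. Hence $Y$ is finite. A proper morphism with finite fibres is finite \cite[\S3.3]{Be90}.
\end{proof}

\subsection{The upper bound}\label{sec:bound}

\begin{Proposition}\label{prop:cohomology}
Let $X$ be as in Proposition \ref{prop:finite}. For every coherent sheaf $\mathcal E$ on $X$, the natural maps
\[
H^i\bigl(\Gamma,H^0(\widetilde X,\mathcal E)\bigr)\longrightarrow H^i(X,\mathcal E)
\]
are isomorphisms. In particular $\dim X\le\operatorname{cd}\Gamma$.
\end{Proposition}

\begin{proof}
By Proposition \ref{prop:finite} and Kiehl's Theorem B for affine space \cite{Kie}, we have $H^q(\widetilde X,\mathcal E)=0$ for $q>0$. The first assertion follows from GAGA and the Cartan--Leray spectral sequence of $\widetilde X\to X^\an$. Serre duality gives $H^{\dim X}(X,\omega^{-m})\ne0$ for large $m$, which proves the second.
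\end{proof}

Combining this with the two cases of Lemma \ref{lem:cd}, we obtain the following two statements.

\begin{Theorem}\label{thm:bound}
A family with basic reduction has dimension at most $r$.
\end{Theorem}

\begin{Corollary}\label{cor:siegel-bound}
A family in a Siegel variety whose reduction has constant Newton polygon has dimension at most $\lfloor g/2\rfloor$.
\end{Corollary}

\begin{Remark}
Consider an integral model at any parahoric level. By Theorem \ref{thm:bound}, a closed subscheme of its basic locus of dimension greater than $r$ is never the special fibre of a proper flat subscheme. This holds for every non-reduced structure and over every ramified extension of the base.
\end{Remark}

The proof also shows that the families which do exist are maximally degenerate, as the curves of \v Cerednik and Drinfeld are.

\begin{Corollary}
Let $X$ be a smooth family of dimension $d$ with basic reduction. In every strictly semistable model of $X$, some point lies on $d+1$ components of the special fibre.
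\end{Corollary}

\begin{proof}
Choose $\mathcal E$ with $H^d(X,\mathcal E)\ne0$. The $\Gamma$-module $H^0(\widetilde X,\mathcal E)$ defines a local system $\mathbb M$ on the topological space $X^\an$, with a map $\mathbb M\to\mathcal E$. The isomorphism of Proposition \ref{prop:cohomology} factors through $H^d(X^\an,\mathbb M)$, so this group is non-zero. But $X^\an$ is homotopy equivalent to the dual complex of the special fibre \cite{Be99}. That complex must therefore have dimension $d$.
\end{proof}

\subsection{Avoiding large central leaves}

\begin{Theorem}\label{thm:construction}
Let $0\le d\le n$. Suppose that $S$ is projective, or that $S$ is a Siegel variety and $d<g$. If $K_p$ is small enough, each connected component $S^0$ of $S$ contains a smooth projective subvariety $X$ of dimension $d$ such that every $x\in X(C)$ has good reduction and
\[
d(b(x))\le d .
\]
If $d\ge1$, we can take $X$ connected with $\pi_1(X)\to\pi_1(S^0)$ surjective. The union of these $X$ is Zariski dense in $S^0$.
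\end{Theorem}

\begin{proof}
\emph{Step 1: the locus to be avoided.} Let $Z\subset\Fl$ be the union of the strata $\Fl^b$ with $d(b)>d$. It is closed by Fact \ref{fact:strata}(2). The specialization map on the adic projective space is closed. So $\bar Z=\spe(Z)$ is Zariski closed in $\mathbb P_k$. We claim that
\begin{equation}\label{eq:dimZ}
\dim\bar Z\le n-d-1 .
\end{equation}

By Fact \ref{fact:strata}(1), a generic point $\zeta$ of $\bar Z$ is the specialization of a rank one point $z\in\Fl^b$ with $d(b)>d$. Let $\tilde k(z)$ be the residue field of the valuation at $z$. It contains $k(\zeta)$. If $t$ is its transcendence degree over $k$, it has a valuation of rank $t$ which is trivial on $k$. Composing valuations gives a chain of $t$ proper specializations starting at $z$. These lie in $\Fl$ because $\Fl$ is proper, and they lie in $\Fl^b$ by Fact \ref{fact:strata}(1). Hence $t\le n-d(b)$, which proves \eqref{eq:dimZ}.

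In the Siegel case we enlarge $\bar Z$ by the locus of Lagrangians in $k^{2g}$ which contain a non-zero vector of $\mathbb F_p^{2g}$. This is a finite union of Lagrangian Grassmannians of dimension $n-g$. Since $d<g$, the bound \eqref{eq:dimZ} remains true.

\emph{Step 2: hypersurfaces.} Take $\mathfrak A$ as in Fact \ref{fact:model}, and shrink $K_p$ so that $S$ maps to $\cA_m^*$. Let $S^*$ be the minimal compactification of $S^0$. It is finite over $\cA_m^*$, and it equals $S^0$ in the projective case.

Since $\bar\pi$ is finite, $B=\bar\pi^{-1}(\bar Z)$ has dimension at most $n-d-1$. Choose a very ample line bundle $\mathfrak L$ on $\mathfrak A$ such that $H^0(\mathfrak A,\mathfrak L)\to H^0(\mathfrak A_k,\mathfrak L)$ is surjective. A general $(n-d)$-tuple of sections over $k$ has no common zero on $B$. Fix one such tuple, and let
\[
\mathcal U\subset H^0(\cA_m^*,\mathfrak L)^{n-d}
\]
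be the set of its lifts. This set is non-empty and $p$-adically open, hence Zariski dense.

Let $X\subset S^*$ be the common zero locus of a tuple in $\mathcal U$. By density, we may require the tuple to lie in any given non-empty Zariski open set. By Bertini's theorem we may thus assume that $X$ has dimension $d$ and that $X\cap S^0$ is smooth. We may also assume that $X$ misses the boundary, which in the Siegel case has codimension $g>d$.

For $d\ge1$, a general such $X$ is connected and its fundamental group surjects onto $\pi_1(S^0)$ \cite[Thm.~1.1]{FL}. We can moreover arrange that $X$ is not contained in a prescribed proper closed subset of $S^0$. This gives the density assertion.

\emph{Step 3: the reduction.} Let $x\in X(C)$ and lift it to $x_\infty\in S_\infty(C)$. The specialization of $x$ in $\mathfrak A_k$ is a common zero of our sections, so it is not in $B$. By Fact \ref{fact:model},
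\[
\spe\pi(x_\infty)\notin\bar Z .
\]
In the Siegel case, Remark \ref{rem:bad} now shows that $x$ has good reduction. In the projective case every point has good reduction, by the proof of Morita's conjecture (see \cite{MP}). Finally $\pi(x_\infty)\notin Z$, so $d(b(x))\le d$ by Fact \ref{fact:strata}(4).
\end{proof}

\subsection{Sharpness}

\begin{Lemma}\label{lem:gap}
If $G^\ad$ is $\Q_p$-simple and $b\in B(G,\mu)$ is not basic, then $d(b)\ge r+1$.
\end{Lemma}

\begin{proof}
We may replace $G$ by $G^\ad_{\Q_p}$. Let $\widetilde W$ be its Iwahori--Weyl group over $\breve\Q_p$, with Frobenius $\sigma$ and set of simple affine reflections $\mathbb S$. By He's theorem \cite[Thm.~3.7]{He} (see also \cite[\S5]{HR}), the class $b$ is represented by a $\sigma$-straight element $w\in\widetilde W$. This means that $\ell(w)=\langle2\rho,\nu_b\rangle$.

Write $w=w'\tau$, with $w'$ in the affine Weyl group and $\ell(\tau)=0$. Then $\tau$ represents the basic class with the same Kottwitz invariant as $b$. So the Frobenius of $J$ acts on $\mathbb S$ by $\theta=\operatorname{Ad}(\tau)\sigma$. Since $J$ is $\Q_p$-simple of rank $r$, there are exactly $r+1$ orbits of $\theta$ on $\mathbb S$. Each of them meets every connected component of the affine Dynkin diagram.

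Suppose that $\ell(w)\le r$. Then a reduced word for $w'$ misses one of these orbits. The remaining reflections generate a finite $\theta$-stable group containing $w'$. Hence $w\sigma=w'\tau\sigma$ acts on the apartment with finite order. So $\nu_b=0$ and $b$ is basic.
\end{proof}

\begin{Corollary}\label{cor:equality}
If $S$ is projective and $G^\ad$ is $\Q_p$-simple, the maximal dimension of a family with basic reduction is $r$.
\end{Corollary}

\begin{proof}
The upper bound is Theorem \ref{thm:bound}. Suppose first that $B(G,\mu)$ has a non-basic element $b$. Then $r<d(b)\le n$, and we apply Theorem \ref{thm:construction} with $d=r$. The resulting variety has basic reduction by Lemma \ref{lem:gap}, and so does its image at the original level.

Otherwise $S$ itself has basic reduction. By \cite[\S6]{Kot} we are then in Drinfeld's case, where $J^\ad$ is a restriction of scalars of $\mathrm{PGL}_{n+1}$. Thus $r=n$.
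\end{proof}

\begin{Corollary}\label{cor:siegel}
Let $g\ge2$. Then $\cA_g$ contains complete subvarieties of dimension $\lfloor g/2\rfloor$ with supersingular reduction and with monodromy of finite index in $\mathrm{Sp}_{2g}(\Z)$. Their union is Zariski dense.
\end{Corollary}

\begin{proof}
By Example \ref{ex:rank} we have $1\le r=\lfloor g/2\rfloor<g$. Apply Theorem \ref{thm:construction} with $d=r$, use Lemma \ref{lem:gap}, and take images in $\cA_g$.
\end{proof}

\begin{Corollary}
For every prime $p$ there is a non-isotrivial smooth family of curves of genus $3$, over a smooth projective curve over $C$, in which the Jacobian of every fibre has good supersingular reduction.
\end{Corollary}

\begin{proof}
Take $g=3$ and $d=1$ in the proof of Theorem \ref{thm:construction}. The locus of decomposable principally polarized threefolds has codimension two, so we may choose the curve $X$ to miss it. Then $X$ lies in the image of the moduli space of smooth curves with level structure. That moduli space is finite over the indecomposable locus, so a finite cover of $X$ carries the required family.
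\end{proof}

\end{document}
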